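\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Tr}{\mathrm{Tr}_4}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ga}{\varGamma}

\title[Massey products of theta liftings]
{Massey products of theta liftings on congruence hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kudla and Millson described the special cycles of arithmetic hyperbolic $n$-manifolds and their cup products by theta series. Bergeron, Millson and Moeglin showed that for congruence subgroups these cycles span the cohomology in degrees below $n/3$. In this paper we study the higher products. We prove that on a closed congruence hyperbolic manifold of simple type every triple Massey product of degree at most $(n-4)/3$ vanishes. For $n\ge10$ the cubic obstructions to conformal and projective deformations vanish as well. We then show that for $n\ge10$ every such manifold has a congruence cover with a nonzero fourfold obstruction, whose fundamental group is therefore not $1$-formal. Thus the Malcev Lie algebra is always quadratic up to class three, and in general not up to class four.
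\end{abstract}

\maketitle

\section{Introduction}

Let $F\neq\Q$ be a totally real field. Let $V$ be a vector space over $F$ with a quadratic form $Q(x)=(x,x)/2$, of signature $(n,1)$ at one real place $\sigma_0$ and positive definite at the others. Its symmetric space is the hyperbolic $n$-space $D$. By a \emph{congruence manifold} we mean the closed manifold $M=\Ga\backslash D$ attached to a torsion-free congruence subgroup $\Ga$ of $\SO(V)\cap\SO_0(n,1)$.

Miyazaki and Saito \cite{MS} gave, over $\Q$, an explicit construction of the theta liftings that belong to certain cohomological representations $\Pi^{b^+,b^-}_{k,0}$ of $\OO(b^+,b^-)$. In signature $(n,1)$ this representation accounts for the first cohomology with coefficients in the harmonic polynomials of degree $k-1$. Two theorems explain the topological role of these liftings and of their analogues of higher genus.
\begin{itemize}
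\item The classes of the totally geodesic special cycles are the Fourier coefficients of holomorphic theta series, and their cup products are given by theta series of higher genus \cite{KM}.
\item These classes span $H^j(M)$ for $j<n/3$ \cite{BMM}.
\end{itemize}

One would like to know whether the cohomology ring so described also determines the real homotopy type. In signature $(n,2)$ the compact quotients are K\"ahler, hence formal \cite{DGMS}, and deformation spaces are cut out by quadratic equations \cite{GM}. In signature $(n,1)$, Bergeron, Millson and Moeglin suggested that the obstructions beyond the cup product should likewise vanish for the flat conformal and projective deformations of $M$ \cite[Remark after Theorem 1.7]{BMM}. As far as we know, the formality of congruence manifolds of large dimension has not been decided.

We find the order at which the analogy with K\"ahler manifolds ends. Let $\mathfrak m$ be the real Malcev Lie algebra of $\Ga$. Let $\mathfrak h$ be the holonomy Lie algebra, that is, the free Lie algebra on $H_1(M,\R)$ modulo the image of the dual of the cup product. Write $\gamma_i$ for the lower central series. Our main results are the following.
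\begin{itemize}
\item On every congruence manifold, every triple Massey product of degree at most $(n-4)/3$ contains zero. The higher products of odd order vanish in a similar range (Theorem \ref{odd}). In particular $\mathfrak m/\gamma_4\simeq\mathfrak h/\gamma_4$ when $n\ge10$.
\item For $n\ge10$, every congruence manifold has a congruence cover for which $\mathfrak m/\gamma_5\not\simeq\mathfrak h/\gamma_5$. Neither this cover nor any of its finite covers is formal (Theorem \ref{fourfold}).
\end{itemize}
The method of the first result also proves the suggestion of \cite{BMM} at order three (Corollary \ref{deformation}). The congruence hypothesis cannot be removed from the vanishing of Massey products (Proposition \ref{noncongruence}). The second result concerns trivial coefficients, so it leaves that suggestion open at order four. We do not claim that the bound $n\ge10$ is optimal.

The vanishing comes from a symmetry that is not induced by an isometry. A natural multilinear form on special cycles is a distribution on tuples of adelic vectors, invariant under the spinor kernel. When there are few vectors it is automatically invariant under the whole orthogonal group. The element $-1$ of that group reverses the coorientation of every hypersurface.

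For the second result we choose six hypersurfaces that meet like the root hyperplanes of type $A_3$. They define a homomorphism from $\Ga$ to the triangular Yang--Baxter group $\Tr$, which is known not to be $1$-formal \cite{BEER}, \cite{SW}. The difficulty is that $H^1(\Ga)$ is much larger than $H^1(\Tr)$, and the additional classes might remove the obstruction. We exclude this by a three-term relation among the restrictions of theta liftings (Proposition \ref{threeterm}). It is derived from the description of a restriction as a theta contraction, as in \cite[Section 8]{MS}.

We use the results of \cite{BMM} and \cite{BC}, and our theorems inherit their dependence on Arthur's endoscopic classification.

Section 2 states the known results that we need. In Section 3 we prove the parity rule, and in Section 4 we deduce the vanishing theorems. Section 5 treats the restrictions of theta liftings. In Section 6 we construct the six hypersurfaces and study multiplication by their classes. The fourfold obstruction is computed in Section 7.

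\section{Special cycles on $\OO(n,1)$}

In this section we fix the notation and recall four known theorems. Cohomology has real coefficients, which we extend to $\mathbb C$ when modular forms are involved.

Put $G=\OO(V)$ and let $\Af$ be the ring of finite adeles of $F$. We denote by $G'(F)$, $G'_v$ and $G'(\Af)$ the images of the spin group over $F$, $F_v$ and $\Af$. By strong approximation $G'(F)$ is dense in $G'(\Af)$. For a compact open subgroup $K\subset G(\Af)$ we set
$$
K'=K\cap G'(\Af),\qquad \Ga_K=K\cap G'(F).
$$
The groups $\Ga_K$ are cofinal among the congruence subgroups. Indeed, the spinor norms of a congruence subgroup form a finite subgroup of $F^\times/F^{\times2}$, and each of its nontrivial elements is a nonsquare at some finite place.

Let $E_d$ be the space of harmonic tensors in $\mathrm{Sym}^d(V_{\sigma_0})$, and put
$$
H^j_d(V)=\varinjlim_K H^j(\Ga_K\backslash D,E_d),\qquad H^j(V)=H^j_0(V).
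$$
The transition maps are injective. The action of $G'(F)$ on these spaces extends to a smooth action of $G'(\Af)$.

We realize $D$ as one sheet of a hyperboloid in $V_{\sigma_0}$. For a totally positive symmetric matrix $T$ of size $j$, put
$$
\Omega_T=\{x\in V^j\mid (x_a,x_b)=2T_{ab}\}.
$$
A point $x\in\Omega_T(F)$ defines the subspace $D_x=D\cap x^\perp$, cooriented by the functions $(\,\cdot\,,x_a)$. It gives a cycle $Z_x=\Ga_x\backslash D_x$ in $\Ga\backslash D$, which we equip with the harmonic part $x_1^{(d)}\in E_d$ of $x_1^d$. For $\varphi\in C_c^\infty(\Omega_T(\Af))$ we set
$$
Z_d(T,\varphi)=\sum_{x\in\Ga_K\backslash\Omega_T(F)}\varphi(x)\,[Z_x\otimes x_1^{(d)}]\in H^j_d(V),
$$
where $K$ is any sufficiently small subgroup fixing $\varphi$. We write $Z=Z_0$. This map is $G'(F)$-equivariant. With $\varphi^-(x)=\varphi(-x)$ we have
\begin{equation}\label{sign}
Z_d(T,\varphi^-)=(-1)^{j+d}Z_d(T,\varphi).
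\end{equation}

\begin{lemma}\label{orbit}
Suppose $j\le n-2$ and $x\in\Omega_T(F)$. Then $K'x\cap\Omega_T(F)=\Ga_Kx$.
\end{lemma}
\begin{proof}
Let $y=kx$ be rational, with $k\in K'$. Witt's theorem gives $\gamma\in G(F)$ with $\gamma x=y$. The groups $\SO(V)$ and $\SO(x^\perp)$ have the same spinor norms over $F$ \cite[101:8]{OM}, so we may take $\gamma\in G'(F)$. Strong approximation for $x^\perp$ gives $k^{-1}\gamma=k_1h$, where $k_1\in K'$ and $h\in G'(F)$ fixes $x$. Then $\gamma h^{-1}\in\Ga_K$ sends $x$ to $y$.
\end{proof}

Thus every connected special cycle has the form $Z_d(T,\varphi)$, and the spanning theorem reads as follows.

\begin{theorem}[{\cite[Theorems 1.5 and 1.14]{BMM}}]\label{span}
For $1\le j<n/3$ and $d\ge0$, the classes $Z_d(T,\varphi)$ span $H^j_d(V)$.
\end{theorem}

Let $\Sc(V)=C_c^\infty(V(\Af))$ carry the Weil representation of $\Mp_2(\Af)\times G(\Af)$. Let $S_\nu$ be the space of holomorphic Hilbert cusp forms of weight $\nu$ and of all levels. It is a unitarizable semisimple representation of $\Mp_2(\Af)$ with finite multiplicities. Fourier expansions are written in $q^t=e^{2\pi i\,\mathrm{tr}(t\tau)}$, and $t\gg0$ means that $t$ is totally positive. We put $Z(t,\varphi)=0$ for all other $t\in F$.

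\begin{theorem}[{\cite{KM}, \cite{Li}; see \cite[Theorem 1.18]{BMM}}]\label{theta}
Suppose $n\ge4$. The series
$$
\vartheta(\varphi)=\sum_{t\gg0}Z(t,\varphi)q^t
$$
defines an $\Mp_2(\Af)$-equivariant map $\Sc(V)\to S_{(n+1)/2}\otimes H^1(V)$, the weight being parallel. For every nonzero $f\in S_{(n+1)/2}$ there is a $\varphi$ such that the Petersson product $(\vartheta(\varphi),f)\in H^1(V)$ is nonzero.
\end{theorem}

\begin{theorem}[{\cite{MVW}, \cite{GT}, \cite[Section 7]{CZ}}]\label{local}
Let $v$ be a finite place and suppose $\dim V\ge8$, so that the dual pair is in the stable range. Let $\pi$ be an irreducible unitary representation of $\Mp_2(F_v)$ which is genuine exactly when $\dim V$ is odd. The maximal $\pi$-isotypic quotient of $C_c^\infty(V_v)$ is $\pi\otimes\Theta(\pi)$, where $\Theta(\pi)$ is a nonzero, irreducible, self-contragredient representation of $G_v$ that determines $\pi$. For unramified data the spherical vectors correspond.
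\end{theorem}

\begin{theorem}[\cite{BC}]\label{gap}
For $0\le i\le n/2-1$, the nonzero eigenvalues of the Laplacian on the $i$-forms of a congruence manifold have a positive lower bound independent of $\Ga$.
\end{theorem}

\section{A parity rule for theta liftings}

\subsection{Invariant distributions}
We begin with a consequence of the criterion of Gelfand--Kazhdan and Bernstein--Zelevinsky.

\begin{lemma}\label{distribution}
Let $v$ be a finite place and $\Omega\subset V_v^r$ a closed $G_v$-stable subset. Suppose that the entries of each point of $\Omega$ lie in a nondegenerate subspace of codimension at least $3$. Then every $G'_v$-invariant distribution on $\Omega$ is $G_v$-invariant.
\end{lemma}
\begin{proof}
The determinant and the spinor norm identify $G_v/G_v'$ with the finite abelian group $\{\pm1\}\times F_v^\times/F_v^{\times2}$. So it suffices to exclude distributions that transform by a nontrivial character $\chi$ of this group.

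The stabilizer of each point contains the orthogonal group of a nondegenerate space of dimension at least $3$, which maps onto $G_v/G'_v$ \cite[91:6]{OM}. Hence $\chi$ takes the value $-1$ on each stabilizer. Since modular characters are positive, no orbit carries a nonzero $\chi$-equivariant distribution. The action is algebraic, so the same holds on $\Omega$ \cite[Theorems 6.9 and 6.15]{BZ}.
\end{proof}

We will verify the hypothesis by noting that any $r$ vectors of a nondegenerate space lie in a nondegenerate subspace of dimension at most $2r$.

\subsection{Multilinear forms on cohomology}

\begin{theorem}\label{parity}
Let $1\le j_i<n/3$ and $d_i\ge0$ for $0\le i\le k$. Suppose that
$$
j_0+2(j_1+\cdots+j_k)\le n-2
$$
and that $\sum_{i=0}^k(j_i+d_i)$ is odd. Then every $G'(F)$-invariant multilinear form $B$ on $\prod_{i=0}^k H^{j_i}_{d_i}(V)$ is zero.
\end{theorem}
\begin{proof}
Fix totally positive matrices $T_i$ of size $j_i$, and put $\Omega=\prod_i\Omega_{T_i}$. The formula
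$$
I(\varphi_0\otimes\cdots\otimes\varphi_k)=B\bigl(Z_{d_0}(T_0,\varphi_0),\ldots,Z_{d_k}(T_k,\varphi_k)\bigr)
$$
defines a $G'(F)$-invariant distribution on $\Omega(\Af)$. Test functions have open stabilizers, so by density $I$ is $G'(\Af)$-invariant.

At a point of $\Omega(F_v)$ the first $j_0$ vectors span a nondegenerate subspace. Projecting the remaining vectors to its complement, we see that all entries lie in a nondegenerate subspace of dimension at most $j_0+2\sum_{i\ge1}j_i\le\dim V-3$. Lemma \ref{distribution}, applied with the test function fixed outside $v$, shows that $I$ is $G_v$-invariant for every finite $v$.

A given test function $\varphi$ is fixed by the product of the elements $-1\in G_v$ over all $v$ outside some finite set. Therefore $I(\varphi^-)=I(\varphi)$. On the other hand (\ref{sign}) gives $I(\varphi^-)=-I(\varphi)$. Hence $I=0$, and Theorem \ref{span} yields $B=0$.
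\end{proof}

\section{The vanishing of odd products}

\subsection{Massey products}
Let $M$ be a congruence manifold. We identify its cohomology with the harmonic forms. Let $H$ be the harmonic projection, and let $h$ be the composite of $d^*$ with the Green operator. The higher products $m_k=H\lambda_k$ are defined recursively by
$$
\lambda_k(a_1,\ldots,a_k)=\sum_{i=1}^{k-1}\pm\, h\lambda_i(a_1,\ldots,a_i)\wedge h\lambda_{k-i}(a_{i+1},\ldots,a_k),
$$
where $h\lambda_1$ means $-\mathrm{id}$. The signs, for which see \cite{Me}, play no role here. These operations form the minimal $A_\infty$-model of the de Rham algebra. The operation $m_k$ has degree $2-k$, and $m_2$ is the cup product. Whenever the Massey product $\langle a,b,c\rangle$ is defined, it contains $\pm m_3(a,b,c)$.

\begin{theorem}\label{odd}
Let $k\ge3$ be odd, let $a_i\in H^{j_i}(M)$ with $j_i\ge1$, and put $j=j_1+\cdots+j_k+2-k$. If $3j+2k\le n+2$, then
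$$
m_k(a_1,\ldots,a_k)=0\quad\hbox{in }H^j(M).
$$
In particular, every triple Massey product of degree at most $(n-4)/3$ contains zero.
\end{theorem}
\begin{proof}
The operators $H$, $h$ and $\wedge$ commute with isometries and with pullback to finite covers. Thus $m_k$ is defined on $H^*(V)$ and is $G'(F)$-equivariant. The $L^2$ inner product divided by the volume is also defined on $H^*(V)$, and is invariant. We apply Theorem \ref{parity} to the form
$$
B(a_0,\ldots,a_k)=\bigl(a_0,m_k(a_1,\ldots,a_k)\bigr),\qquad j_0=j,\quad d_i=0.
$$
Here $j_i\le j<n/3$ and $j_0+2\sum_{i\ge1}j_i=3j+2k-4\le n-2$. The total degree $2j+k-2$ is odd. Hence $B=0$.
\end{proof}

By Chen's theorem \cite{Ch}, $\mathfrak m$ is the completed free Lie algebra on $H_1(M)$ modulo the relations $\sum_{k\ge2}m_k^\vee(s)$, $s\in H_2(M)$. Here $m_k^\vee$ is dual to the product of $k$ classes of degree one, and $m_k^\vee(s)$ is homogeneous of degree $k$. The case $j=2$ of the theorem therefore gives the following.

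\begin{corollary}\label{malcev}
Suppose $n\ge10$. Then $\mathfrak m/\gamma_4\simeq\mathfrak h/\gamma_4$. For every $c\le(n-4)/2$ the Lie algebra $\mathfrak m/\gamma_{c+1}$ has an involution acting by $-1$ on its abelianization.
\end{corollary}

\subsection{Conformal and projective deformations}
Let $\mathfrak g$ be $\mathfrak{so}(n+1,1)$ or $\mathfrak{sl}_{n+1}(\R)$. It has the symmetric decomposition $\mathfrak g=\mathfrak{so}(n,1)\oplus E_d$, with $d=1$ or $d=2$ respectively. The deformations of the inclusion of $\Ga$ in the corresponding group are governed by the Kuranishi map $\sum_{k\ge2}\mu_k$ from $H^1(M,\mathfrak g)$ to $H^2(M,\mathfrak g)$. For a harmonic form $\eta$ its terms are given by $\eta_1=\eta$ and
$$
\eta_k=-\tfrac12h\sum_{0<i<k}[\eta_i,\eta_{k-i}],\qquad
\mu_k(\eta)=\tfrac12H\sum_{0<i<k}[\eta_i,\eta_{k-i}].
$$
We use an $\SO_0(n,1)$-invariant metric on the flat bundle for which the two summands are orthogonal.

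\begin{corollary}\label{deformation}
One has $\mu_k=0$ for every odd $k\le(n-4)/2$. In particular, for $n\ge10$, an infinitesimal conformal or projective deformation of $M$ that extends to second order extends to third order.
\end{corollary}
\begin{proof}
By Calabi--Weil rigidity $H^1(M,\mathfrak g)=H^1(M,E_d)$. Hence for odd $k$ the values of $\mu_k$ lie in $H^2(M,E_d)$. Polarizing $\mu_k$ and pairing with $H^2_d(V)$ gives an invariant form with $j_0=2$ and $j_1=\cdots=j_k=1$. We have $2+2k\le n-2$, and $2+d+k(1+d)$ is odd. So Theorem \ref{parity} applies.
\end{proof}

\subsection{Noncongruence covers}

\begin{proposition}\label{noncongruence}
Suppose $n\ge3$. Every congruence manifold has a finite cover with a triple Massey product of classes of degree one that does not contain zero.
\end{proposition}
\begin{proof}
Let $E$ be the Heisenberg $3$-manifold. All products on $H^1(E)$ vanish, and $\langle a,a,b\rangle=\{\mu\}$ with $\mu\neq0$ for a basis $a,b$ of $H^1(E)$.

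A special cycle of dimension three is a closed hyperbolic manifold. By \cite{Su} it has a finite cover that maps to $E$ with nonzero degree. By \cite{BHW}, geometrically finite subgroups of $\Ga$ are virtual retracts. Since all these manifolds are aspherical, we obtain a closed oriented $3$-manifold $B$, a finite cover $M'$ of $M$, and maps $B\to M'\to E$ whose composite $f$ has nonzero degree.

If the product of the pulled back classes on $M'$ contained zero, then $f^*\mu$ would lie in $f^*a\cup H^1(B)+H^1(B)\cup f^*b$. The projection formula would give $\deg(f)\mu=0$, a contradiction.
\end{proof}

\section{Restrictions of theta liftings}

In this section we find a linear relation among the restrictions of a class in $H^1(V)$ to three hypersurfaces through a common subspace of codimension two.

\subsection{Families of cusp forms}
A \emph{cuspidal family of weight $\nu$ on $V$} is an $\Mp_2(\Af)$-equivariant linear map $f:\Sc(V)\to S_\nu$. We write $f(\varphi)=\sum_tf_t(\varphi)q^t$. The results of Section 2 imply that in the Kudla--Millson weight every family consists of periods of $\vartheta$.

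\begin{proposition}\label{family}
Suppose $n\ge7$, and let $f$ be a cuspidal family of parallel weight $(n+1)/2$ on $V$. Then there is a linear functional $c$ on $H^1(V)$ such that $f_t(\varphi)=c(Z(t,\varphi))$ for all $t$ and $\varphi$.
\end{proposition}
\begin{proof}
Write $S_{(n+1)/2}=\bigoplus_\pi\pi\otimes m(\pi)$, and put
$$
\Theta(\pi)=\bigotimes_v\Theta(\pi_v),\qquad \mathcal T=\bigoplus_\pi m(\pi)^*\otimes\Theta(\pi).
$$
The isotypic quotients give a map $\Sc(V)\to S_{(n+1)/2}\otimes\mathcal T$. By its universal property, $f$ is obtained from it by a functional on $\mathcal T$, and $\vartheta$ by a $G'(\Af)$-equivariant map $\iota:\mathcal T\to H^1(V)$. It suffices to show that $\iota$ is injective.

The local lifts are self-contragredient. So a $G'_v$-homomorphism $\Theta(\pi_v)\to\Theta(\pi'_v)$ defines a $G'_v$-invariant distribution on $V_v^2$. By Lemma \ref{distribution} it is a $G_v$-homomorphism. Restriction to the normal subgroup $G_v'$ of finite index preserves semisimplicity. Theorem \ref{local} now shows that the $\Theta(\pi)$ are irreducible and pairwise inequivalent under $G'(\Af)$.

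Consequently a nonzero kernel of $\iota$ would contain $\ell\otimes\Theta(\pi)$ for some $\pi$ and some nonzero $\ell\in m(\pi)^*$. Every $\vartheta(\varphi)$ would then be orthogonal to the corresponding copy of $\pi$ in $S_{(n+1)/2}$, contrary to Theorem \ref{theta}.
\end{proof}

\subsection{A three-term relation}
Let $x\in V$ with $Q(x)\gg0$. We denote the restriction $H^1(V)\to H^1(x^\perp)$ by $\delta\mapsto\delta|_x$. Consider a vector $ax+w$ of totally positive norm, with $w\perp x$. Its hyperplane meets $D_x$ transversally exactly when $Q(w)\gg0$, and the intersection is then the hyperplane of $w$. If $w=0$ its class restricts to zero, since the normal bundle is trivial. This gives the contraction formula
\begin{equation}\label{contraction}
Z(t,\varphi)|_x=\sum_{a\in F}Z\bigl(t-Q(ax),\varphi(ax+\cdot\,)\bigr).
\end{equation}

From now on we suppose that $n\ge10$. For an $\mathcal O_F$-lattice $L\subset V$, a positive integer $N$ and $w\in V$ with $Q(w)\gg0$, put
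$$
z_N(w)=Z\bigl(Q(w),\mathbf 1_{w+N\widehat L}\bigr).
$$

\begin{proposition}\label{threeterm}
Let $U\subset V$ be a totally positive plane with an area form $\det$. Let $x_1,x_2,x_3\in U$ be pairwise independent with $x_1+x_2+x_3=0$, and put $h_i(u)=\sigma_0(\det(x_i,u))$. Let $y\in U^\perp$ satisfy $Q(y)\gg0$. Then there are linear functionals $c_i$ on $H^1(x_i^\perp)$ with the following properties.

\medskip
\noindent
{\rm (i)} One has $c_1(\delta|_{x_1})+c_2(\delta|_{x_2})+c_3(\delta|_{x_3})=0$ for every $\delta\in H^1(V)$.

\medskip
\noindent
{\rm (ii)} Fix $L$ and a finite set $S\subset U$. For every sufficiently divisible $N$ there is a number $C_N\ne0$ such that
$$
c_i\bigl(z_N(u+y)|_{x_i}\bigr)=C_Nh_i(u)\quad(u\in S),\qquad
c_i\bigl(z_N(u)|_{x_i}\bigr)=0\quad(0\neq u\in S).
$$
\end{proposition}
\begin{proof}
Put $V_0=U^\perp$ and $s=Q(y)$. Let $\nu$ be the weight equal to $(n-3)/2$ at $\sigma_0$ and to $(n-1)/2$ at the other real places. The space $S_\nu$ is nonzero. Rescaling $\tau$ by a totally positive element, we find an irreducible $\pi\subset S_\nu$ on which the $s$-th Fourier coefficient is nonzero. By Theorem \ref{local}, $\Sc(V_0)$ has a nonzero quotient $\pi\otimes\Theta(\pi)$. A nonzero smooth functional on $\Theta(\pi)$ gives a cuspidal family $g$ of weight $\nu$ on $V_0$ with $g_s\ne0$.

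By equivariance under the unipotent subgroup, $g_s$ factors through restriction to the adelic quadric $Q=s$. It is invariant under an open subgroup of $\OO(V_0)(\Af)$. Hence it is the product of an invariant measure on the quadric and a nonzero locally constant function. After translating $g$ we may assume that this function is nonzero at $y$. Then, with $L_0=L\cap V_0$,
$$
C_N=g_s\bigl(\mathbf 1_{y+N\widehat{L_0}}\bigr)\neq0
$$
for all sufficiently divisible $N$.

Write $U=Fx_i\oplus Fw_i$ orthogonally, so that $x_i^\perp=Fw_i\oplus V_0$. The unary theta series
$$
\phi\mapsto\sum_{b\in F}h_i(bw_i)\phi(bw_i)q^{Q(bw_i)}
$$
is equivariant. It has weight $3/2$ at $\sigma_0$ and $1/2$ at the other real places. Its product with $g$ is therefore a cuspidal family of parallel weight $n/2$ on $x_i^\perp$. Let $c_i$ be the functional attached to this family by Proposition \ref{family}. Since $h_i(x_i)=0$, formula (\ref{contraction}) gives
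\begin{equation}\label{functional}
c_i\bigl(Z(t,\varphi)|_{x_i}\bigr)=\sum_{u'\in U}h_i(u')\,g_{t-Q(u')}\bigl(\varphi(u'+\cdot\,)\bigr).
\end{equation}
The sum is finite. As $h_1+h_2+h_3=0$, assertion (i) follows from Theorem \ref{span}.

For the classes in (ii), a nonzero term of (\ref{functional}) has $u'\in u+N\,\mathrm{pr}_U(L)$ and $t-Q(u')\gg0$. Since $U$ is totally positive, this forces $u'=u$ when $N$ is large. For $z_N(u+y)$ the remaining term is $C_Nh_i(u)$. For $z_N(u)$ it is zero, because $g_0=0$.
\end{proof}

\section{An arrangement of six hypersurfaces}

\subsection{A choice of the level}
Take a basis of $V$ whose first three vectors $e_1,e_2,e_3$ span a totally positive subspace. Let $L^*$ be the $\mathcal O_F$-span of this basis and $L$ its dual lattice. Put
$$
e_4=0,\qquad x_{ij}=e_i-e_j\quad(1\le i\ne j\le4).
$$
The letters $e,f$ will denote pairs $ij$ with $i<j$. Any linearly independent set of the six vectors $x_e$ is part of a basis of $L^*$. We call the six hyperplanes $D_{x_e}$ the \emph{model}, and their intersections its \emph{flats}.

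Fix an even integer $N_0$ with two properties. For $v\nmid N_0$, we have $L_v=L_v^*$, and the Gram determinants of the independent sets of the $x_e$ are units. For $v\mid N_0$, we have $N_0L_v\subset2\mathfrak p_vL_v^*$. For a multiple $N$ of $N_0$ we set
$$
K=\{k\in\SO(V)(\Af)\mid(k-1)\widehat{L^*}\subset N\widehat L\},\qquad \Ga=\Ga_K,\qquad M=\Ga\backslash D.
$$
We take $N$ so divisible that $\Ga$ is torsion-free and $K_v\subset G'_v$ for $v\mid2$. For odd $v\mid N$ this inclusion holds because $K_v$ is a pro-$p$ group with $p$ odd.

The following lemma adapts Millson's argument for embedding a hypersurface \cite{Mi}.

\begin{lemma}\label{separation}
Let $R>0$ be given and let $N$ be sufficiently divisible. Then $z_N(x_e)=[Z_{x_e}]$ on $M$. Moreover, any set of vectors in $\bigcup_e\Ga x_e$ whose hyperplanes are pairwise at distance at most $R$ has the form $\{\gamma x_e\}_{e\in I}$ for a single $\gamma\in\Ga$.
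\end{lemma}
\begin{proof}
Let $a_1,\ldots,a_r$ be independent vectors among the $x_e$, and let $y_i\in a_i+NL$ have the same Gram matrix. We claim that $(y_i)\in\Ga(a_i)$. By Lemma \ref{orbit} it suffices to find an element of $K_v\cap G'_v$ sending $(a_i)$ to $(y_i)$ for each finite $v$.

For $v\nmid N$ both tuples span unimodular sublattices of $L_v$. Witt cancellation gives such an element in $\OO(L_v)$. We correct its determinant and spinor norm on the orthogonal complement.

For $v\mid N$ put $s_i=(y_i+a_i)/2$ and $d_i=(y_i-a_i)/2$. The $s_i$ are part of a basis of $L_v^*$, so there are $t_i\in L_v$ with $(t_i,s_j)=\delta_{ij}$. The matrix $c_{ij}=(d_i,s_j)$ is skew-symmetric. The operator
$$
Au=\sum_i\bigl((u,t_i)d_i-(u,d_i)t_i\bigr)+\sum_{i,j}c_{ij}(u,t_j)t_i
$$
is skew-adjoint, sends $s_i$ to $d_i$, and maps $L_v^*$ into $\frac N2L_v\subset\mathfrak p_vL_v^*$. Hence $(1-A)^{-1}(1+A)$ lies in $K_v$ and sends $a_i$ to $y_i$. This proves the claim. Its case $r=1$ is the first assertion.

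Suppose that $y\in\Ga x_e$ and $y'\in\Ga x_f$ have hyperplanes at distance at most $R$. All conjugates of $(y,y')$ are then bounded independently of $N$, and $(y,y')-(x_e,x_f)\in N\mathcal O_F$. So $(y,y')=(x_e,x_f)$ for large $N$. If $e=f$, this gives $y=y'$, since $V$ is anisotropic. Thus a set as in the lemma has the Gram matrix of a subset of the $x_e$. By anisotropy it satisfies the same linear relations. We conclude by applying the claim to a maximal independent subset.
\end{proof}

It follows that the $Z_e=Z_{x_e}$ are embedded, connected, cooriented hypersurfaces of $M$. They meet locally as in the model, and all their intersections are connected. In codimension two there are seven of these: four of the form $Y_{ijk}=Z_{ij}\cap Z_{jk}\cap Z_{ik}$, and three of the form $Y_{ij|kl}=Z_{ij}\cap Z_{kl}$. Each $Z_e$ contains three of the seven. Any two of them meet in $X=\bigcap_eZ_e$, which has codimension three. We write $z_{ij}=-z_{ji}\in H^1(M)$ for the class of $Z_{x_{ij}}$.

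\subsection{A Lefschetz property}
We use the spectral gap to show that this configuration injects in homology. The idea is due to Bergeron \cite{Be}. We need a version that is uniform in the subgroup.

\begin{lemma}\label{lefschetz}
There is a constant $R_0$, independent of the congruence subgroup $\Ga$, with the following property. Let $\Lambda\subset\Ga$ act cocompactly on a nonempty closed convex set $C\subset D$. Suppose that the $R_0$-neighborhood of $\Lambda\backslash C$ in $W=\Lambda\backslash D$ embeds in $M$. Then $H_{n-j}(W)\to H_{n-j}(M)$ is injective for $1\le j\le3$.
\end{lemma}
\begin{proof}
We identify $H_{n-j}(W)$ with $H^j_c(W)$. Let $r$ be the distance to $\Lambda\backslash C$, and let $\Phi_s$ be its gradient flow on $\{r>1\}$. The maps $\Phi_s$ are bi-Lipschitz onto their images. The level sets of $r$ have principal curvatures between $\tanh r$ and $\coth r$ almost everywhere. So $\Phi_s$ expands their tangent vectors by $e^s$, up to a bounded factor.

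For a closed $L^2$ form $\omega$ of degree $j$ it follows that
$$
\|\Phi_s^*\omega\|\le c_1e^{(j-\frac{n-1}2)s}\|\omega\|,
$$
and the exponent is negative. Thus $b=-\int_0^\infty\iota_{\partial_r}\Phi_s^*\omega\,ds$ converges in $L^2$ and satisfies $db=\omega$ on $\{r>1\}$. Fix a cutoff $\chi(r)$ equal to $1$ for $r\le3/2$ and to $0$ for $r\ge2$, and put
$$
\omega^\flat=\omega-d((1-\chi)b)=\chi\omega+d\chi\wedge b.
$$
This form is closed and supported in $\{r\le2\}$, and $\|\omega^\flat\|\le c_2\|\omega\|$. If $\omega$ has compact support, then so has $(1-\chi)b$, and $[\omega^\flat]=[\omega]$ in $H^j_c(W)$. The constants depend only on $n$.

Let $0\ne\eta\in H^j_c(W)$. The closed $L^2$ forms $\omega$ with $[\omega^\flat]=\eta$ make up a nonempty closed affine space. Take $\omega$ of least norm in it. This space also contains $\omega^\flat$, and it contains $\omega+d\phi$ for every compactly supported smooth $\phi$. Therefore
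$$
\omega\ne0,\qquad d^*\omega=0,\qquad\|\omega\|^2=(\omega^\flat,\omega).
$$

Suppose that $\omega^\flat$ is exact on $M$. By Theorem \ref{gap} we can write $\omega^\flat=d\xi$ on $M$ with $\|\xi\|\le c_3\|\omega\|$, where $c_3$ is independent of $\Ga$ and $\Lambda$. Choose a cutoff $\chi_1(r)$ equal to $1$ for $r\le2$ and supported in $\{r<R_0\}$, with $|d\chi_1|\le2/R_0$. Computing on $M$, we get
$$
\|\omega\|^2=(d\xi,\chi_1\omega)=(\xi,d^*(\chi_1\omega))\le\frac{2c_3}{R_0}\|\omega\|^2.
$$
This is impossible when $R_0$ is large.
\end{proof}

\begin{lemma}\label{union}
Let $N$ be sufficiently divisible, and let $\U\subset M$ be the image of a nonempty union of flats of the model. Then $H_{n-j}(\U)\to H_{n-j}(M)$ is injective for $1\le j\le3$.
\end{lemma}
\begin{proof}
First let $p$ and $p'$ lie on flats $A$ and $A'$ of the model. The flats have a common point and triangles are thin. So some point of $[p,p']$ is within a bounded distance of both $A$ and $A'$. The normal vectors of the model span a positive definite space, so this point is within a bounded distance of $A\cap A'$. Hence $p$ and $p'$ are joined in $A\cup A'$ by a path of length at most $d(p,p')+c$, where $c$ depends only on the model.

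Now let $\widetilde\U$ be a component of the preimage of $\U$ in $D$, with stabilizer $\Lambda$. Apply Lemma \ref{separation} with a large $R$. Lifted flats that are pairwise within distance $R$ belong to one translate of the model, and so have a common point. In particular, distinct components are at least $R$ apart.

A shortest path in $\widetilde\U$ is now an $R$-local $(1,c)$-quasigeodesic. For large $R$, the local-to-global theorem \cite[Chapter 3]{CDP} shows that $\widetilde\U$ is uniformly quasiconvex. Its closed convex hull $C$ therefore lies in the open $c'$-neighborhood of $\widetilde\U$, with $c'$ independent of $R$ and $N$.

Take $R>2(R_0+c')$. The lifted flats and their $c'$-neighborhoods are locally finite convex covers with the same nerve. So the inclusion of $\widetilde\U$ in its $c'$-neighborhood is a homotopy equivalence. As it factors through $C$, the space $\widetilde\U$ is contractible. Hence $\U=\Lambda\backslash\widetilde\U\to\Lambda\backslash D$ is a homotopy equivalence, and Lemma \ref{lefschetz} applies.
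\end{proof}

Let $\iota_e:H^1(Z_e)\to H^2(M)$ be the Gysin map. Let $B_e\subset H^1(Z_e)$ be the span of the classes of the three submanifolds $Y$ contained in $Z_e$.

\begin{corollary}\label{gysin}
Let $N$ be sufficiently divisible.

\medskip
\noindent
{\rm (i)} The seven classes $[Y]\in H^2(M)$ are linearly independent, and $[X]\ne0$ in $H^1(Y)$ for each $Y$.

\medskip
\noindent
{\rm (ii)} If $\eta_e\in H^1(Z_e)$ and $\sum_e\iota_e\eta_e=0$, then $\eta_e\in B_e$ for every $e$.
\end{corollary}
\begin{proof}
For (i) we apply Lemma \ref{union} to $\bigcup Y$ and to $X$. In particular each $Y\setminus X$ is connected.

For (ii) triangulate $\bigcup Z_e$ compatibly with all intersections, and represent $\eta_e$ by an $(n-2)$-cycle $\zeta_e$ in $Z_e$. By Lemma \ref{union} we have $\sum\zeta_e=\partial\sum b_e$, with chains $b_e$ in $Z_e$. The cycle
$$
\zeta_e-\partial b_e=-\sum_{f\ne e}(\zeta_f-\partial b_f)
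$$
is supported on the three submanifolds $Y$ in $Z_e$. Its multiplicity is constant on each connected manifold $Y\setminus X$. Hence it is a combination of their fundamental cycles.
\end{proof}

\subsection{Multiplication by the classes of the hypersurfaces}
Let $A^1\subset H^1(M)$ be the span of the $z_e$. Let $A^2=A^1\cup A^1$, which is the span of the seven classes $[Y]$.

\begin{proposition}\label{division}
Let $N$ be sufficiently divisible, and let $\alpha=\sum a_ez_e$ with all $a_e\ne0$. Then
$$
A^2\cap\bigl(\alpha\cup H^1(M)\bigr)=\alpha\cup A^1.
$$
\end{proposition}
\begin{proof}
Suppose that $\alpha\cup\delta\in A^2$. We have $\alpha\cup\delta=\sum_ea_e\iota_e(\delta|_{Z_e})$ and $A^2=\sum_e\iota_eB_e$. So Corollary \ref{gysin} (ii) gives $\delta|_{Z_e}\in B_e$ for all $e$. We will show that all these restrictions vanish after $\delta$ is changed by an element of $A^1$. This will prove the proposition.

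Let $\{i,j,k,l\}=\{1,2,3,4\}$. On $Z_{ij}$ we have $z_{ij}=0$, $z_{ik}=z_{jk}$ and $z_{il}=z_{jl}$. The space $B_{ij}$ is spanned by the restrictions of $z_{ik}$, $z_{il}$ and $z_{kl}$. Subtracting a suitable multiple of each $z_{kl}$ from $\delta$, we may assume for every pair $\{i,j\}$ that
$$
\delta|_{Z_{ij}}=\bigl(p_{ij}^k\,z_{ik}+p_{ij}^l\,z_{il}\bigr)\big|_{Z_{ij}}.
$$
On $Y_{ijk}$ the classes $z_{ij},z_{jk},z_{ik}$ vanish. The classes $z_{il},z_{jl},z_{kl}$ restrict to one and the same class $\pm[X]$, which is nonzero. Hence $p_{ij}^l=p_{jk}^l=p_{ik}^l$. Call this number $p$.

Let $U$ be the plane spanned by $x_{ij},x_{jk},x_{ki}$, whose sum is zero. For $a=i,j,k$ we have $x_{al}=u_a+y$ with $u_a\in U$ and a common $y\in U^\perp$, and $Q(y)\gg0$. We apply Proposition \ref{threeterm} to these data, with $S$ consisting of the $u_a$ and their differences. None of the data depends on $N$. By Lemma \ref{separation} the classes $z_N(x_e)$ are the $z_e$, and the three-term relation becomes
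\begin{align*}
0&=p\,C_N\,\sigma_0\bigl(\det(x_{ij},u_i)+\det(x_{jk},u_j)+\det(x_{ki},u_i)\bigr)\\
&=p\,C_N\,\sigma_0\bigl(\det(x_{jk},x_{ji})\bigr).
\end{align*}
Thus $p=0$. This holds for each of the four values of $l$, so $\delta|_{Z_e}=0$ for all $e$.
\end{proof}

\section{The fourfold obstruction}

\subsection{Twisted cohomology}
Let $\Delta$ be a group and $\alpha\in H^1(\Delta,\R)$. We let $\Delta$ act on $R_k=\R[t]/(t^k)$ through the character $e^{t\alpha}$. We say that $\beta\in H^1(\Delta,\R)$ \emph{lifts modulo $t^k$} if it lies in the image of $H^1(\Delta,R_k)$. The successive obstructions to lifting are $\alpha\cup\beta$ and the special Massey products $\langle\alpha,\alpha,\beta\rangle$, $\langle\alpha,\alpha,\alpha,\beta\rangle,\ldots$ of Novikov and Farber (see \cite{Pa}).

Let $\partial_k:H^1(\Delta,R_k)\to H^2(\Delta,\R)$ be the connecting map attached to $R_{k+1}\to R_k$. Then
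\begin{equation}\label{connecting}
\partial_1\delta=\alpha\cup\delta,\qquad\partial_{k+1}(tc)=\partial_kc,
\end{equation}
and the kernel of $H^1(\Delta,R_{k+1})\to H^1(\Delta,\R)$ is $tH^1(\Delta,R_k)$.

\begin{lemma}\label{third}
Let $\Ga$ be a torsion-free congruence subgroup. If $\alpha\cup\delta=0$ in $H^2(\Ga)$, then $\delta$ lifts modulo $t^3$.
\end{lemma}
\begin{proof}
Take harmonic representatives and use the differential $d+t\alpha\wedge$. The form $\xi=h(\alpha\wedge\delta)$ satisfies $d\xi=\alpha\wedge\delta$. The closed form $\alpha\wedge\xi$ has harmonic part $\pm m_3(\alpha,\alpha,\delta)$. By Theorem \ref{odd} it equals $d\xi'$ for some $\xi'$. Then $\delta-t\xi+t^2\xi'$ is a cocycle modulo $t^3$.
\end{proof}

\subsection{The Yang--Baxter group}
The group $\Tr$ of \cite{BEER} has six generators $g_{ij}=g_{ji}^{-1}$ and seven relations:
$$
g_{ij}g_{kl}=g_{kl}g_{ij}\quad(\{i,j,k,l\}=\{1,2,3,4\}),
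$$
$$
g_{ij}g_{ik}g_{jk}=g_{jk}g_{ik}g_{ij}\quad(i<j<k).
$$
We need its failure of $1$-formality in an explicit form. Define $\alpha,\beta\in H^1(\Tr,\Q)$ by the following values on the generators:
\begin{equation}\label{table}
\begin{array}{c|cccccc}
e&12&34&13&24&14&23\\\hline
a_e=\alpha(g_e)&1&1&1/2&1/2&-2/3&-2\\
\beta(g_e)&-1&-1&1/2&1/2&0&0
\end{array}
\end{equation}

\begin{lemma}\label{yangbaxter}
On $\Tr$ the class $\beta$ lifts modulo $t^3$, but not modulo $t^4$.
\end{lemma}
\begin{proof}
Put $a_{ji}=-a_{ij}$ and $\lambda_{ij}=e^{ta_{ij}}$. The values of a cocycle on the generators can be written uniquely as
$$
c(g_{ij})=r_{ij}\,\frac{\lambda_{ij}-1}{t},\qquad r_{ij}=r_{ji}\in R_k.
$$
The commutation relations hold exactly when $r_{ij}\equiv r_{i'j'}$ modulo $t^{k-1}$ for complementary pairs $ij$ and $i'j'$. Denote the common values for $12|34$, $13|24$, $14|23$ by $\rho_1,\rho_2,\rho_3$, and put
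$$
w_1=\rho_2-\rho_3,\qquad w_2=\rho_3-\rho_1,\qquad w_3=\rho_1-\rho_2=-w_1-w_2.
$$
For a lift of $\beta$ we have $\rho\equiv(-1,1,0)$ and $w\equiv(1,1,-2)$ modulo $t$.

Next consider a triangle, and label its cyclically oriented edges by $a,b,d$ so that its relation reads $g_ag_d^{-1}g_b=g_bg_d^{-1}g_a$. The values of $c$ on the two sides differ by
$$
\frac{r_a(\lambda_a-1)(\lambda_d-\lambda_b)+r_b(\lambda_b-1)(\lambda_a-\lambda_d)+r_d(\lambda_d-1)(\lambda_b-\lambda_a)}{t\lambda_d}.
$$
This is a unit times $t\bigl(r_a(\kappa_b-\kappa_d)+r_b(\kappa_d-\kappa_a)+r_d(\kappa_a-\kappa_b)\bigr)$, where
$$
\kappa_{ij}=-\kappa_{ji}=\frac t2\coth\frac{ta_{ij}}2\equiv\frac1{a_{ij}}+\frac{a_{ij}t^2}{12}\pmod{t^4}.
$$
Each triangle has one edge in each of the three pairings. Write $w_{ij}$ for the $w_s$ of the pairing that contains $ij$. Then the relation of a triangle $ijl$ holds exactly when
\begin{equation}\label{triangle}
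w_{ij}\kappa_{ij}+w_{jl}\kappa_{jl}+w_{li}\kappa_{li}\equiv0\pmod{t^{k-1}}.
\end{equation}

For $w=(1,1,-2)$ the table gives $w_{ij}\kappa_{ij}\equiv j-i$ modulo $t^2$. So (\ref{triangle}) holds for $k=3$ and all four triangles.

For $k=4$ the triangles $123$ and $124$ require, modulo $t^3$,
$$
w_1\Bigl(\frac32+\frac{t^2}4\Bigr)\equiv w_2\Bigl(\frac32-\frac{t^2}8\Bigr),\qquad
w_1\Bigl(\frac12-\frac{t^2}{36}\Bigr)\equiv w_2\Bigl(\frac12-\frac{t^2}{72}\Bigr).
$$
The first gives $w_2/w_1\equiv1+t^2/4$, and the second gives $w_2/w_1\equiv1-t^2/36$. These are incompatible.
\end{proof}

\subsection{The failure of formality}
We return to the manifold $M=\Ga\backslash D$ of Section 6. To a loop in general position we attach the word in the $g_e^{\pm1}$ that records its signed crossings with the hypersurfaces $Z_e$. A small loop around $Y_{ij|kl}$ reads a commutation relation. A small loop around $Y_{ijk}$ reads the relation of the triangle, because $x_{ik}=x_{ij}+x_{jk}$. A homotopy in general position misses $X$. So we obtain a homomorphism
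$$
\psi:\Ga\to\Tr,
$$
and $\psi^*$ sends the basis of $H^1(\Tr)$ dual to the $g_e$ to the classes $z_e$.

The image of $\psi^*$ in degree two contains $A^2$, which has dimension seven by Corollary \ref{gysin}. As $\Tr$ has seven relations, $\dim H^2(\Tr)\le7$. Hence $\psi^*$ identifies $H^2(\Tr)$ with $A^2$. We keep the names $\alpha,\beta$ for the pullbacks of the classes (\ref{table}). Proposition \ref{division} now says that the map
\begin{equation}\label{injection}
H^2(\Tr)/\bigl(\alpha\cup H^1(\Tr)\bigr)\longrightarrow H^2(\Ga)/\bigl(\alpha\cup H^1(\Ga)\bigr)
\end{equation}
is injective.

\begin{theorem}\label{fourfold}
Suppose $n\ge10$. Every congruence manifold has a congruence cover $M$ with classes $\alpha,\beta\in H^1(M,\Q)$ such that $\beta$ lifts modulo $t^3$ but not modulo $t^4$. For $M$, and for every finite cover of $M$, one has
$$
\mathfrak m/\gamma_5\not\simeq\mathfrak h/\gamma_5.
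$$
In particular, none of these manifolds is formal, and none of their fundamental groups is $1$-formal.
\end{theorem}
\begin{proof}
For sufficiently divisible $N$, the manifold $M$ of Section 6 covers the given one. By Lemma \ref{yangbaxter} there is a lift $c\in H^1(\Tr,R_3)$ of $\beta$. Put $o=\partial_3c$. If $o=\alpha\cup\delta$ on $\Tr$, then $\partial_3(c-t^2\delta)=0$ by (\ref{connecting}), contrary to that lemma. Therefore the injectivity of (\ref{injection}) gives
\begin{equation}\label{survives}
\psi^*o\notin\alpha\cup H^1(\Ga).
\end{equation}

Suppose that $\beta$ lifts modulo $t^4$ on $\Ga$. Then it has a lift $c'\in H^1(\Ga,R_3)$ with $\partial_3c'=0$. Write $\psi^*c-c'=tc_1$ with $c_1\in H^1(\Ga,R_2)$, so that $\psi^*o=\partial_2c_1$. The reduction $\delta$ of $c_1$ modulo $t$ satisfies $\alpha\cup\delta=0$. By Lemma \ref{third} it has a lift $c_1'\in H^1(\Ga,R_2)$ with $\partial_2c_1'=0$. Writing $c_1-c_1'=t\delta'$, we get $\psi^*o=\alpha\cup\delta'$, which contradicts (\ref{survives}). This proves the first assertion.

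If $\beta$ lifted modulo $t^4$ on a subgroup of finite index, the transfer divided by the index would give a lift on $\Ga$. So the first assertion holds on every finite cover.

Finally, suppose that $\mathfrak m/\gamma_5\simeq\mathfrak h/\gamma_5$ for one of these covers, with group $\Ga'$. The natural surjection $\mathfrak h/\gamma_5\to\mathrm{gr}(\mathfrak m/\gamma_5)$ is then bijective by dimension. After composing with a graded automorphism, we may therefore assume that the given isomorphism induces the identity on $H_1$.

Let $\R$ act on the abelian Lie algebra $R_4$ through multiplication by $t$. The Lie algebra $R_4\rtimes\R$ is nilpotent of class four. Since $\alpha\cup\beta=0$, the map $x\mapsto(\beta(x),\alpha(x))$ on $H_1$ extends to a homomorphism from $\mathfrak h/\gamma_5$ to this Lie algebra. Exponentiating, we obtain a homomorphism from $\Ga'$ to the group $R_4\rtimes\R$. Its second component is $\alpha$, and its first component is a cocycle lifting $\beta$ modulo $t^4$. This contradiction completes the proof.
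\end{proof}

\begin{thebibliography}{DGMS}

\bibitem[BEER]{BEER} L. Bartholdi, B. Enriquez, P. Etingof and E. Rains, \emph{Groups and Lie algebras corresponding to the Yang--Baxter equations}, J. Algebra 305 (2006), 742--764.

\bibitem[Be]{Be} N. Bergeron, \emph{Lefschetz properties for arithmetic real and complex hyperbolic manifolds}, Int. Math. Res. Not. (2003).

\bibitem[BC]{BC} N. Bergeron and L. Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour le spectre et la topologie des vari\'et\'es hyperboliques}, Invent. Math. 192 (2013), 505--532.

\bibitem[BHW]{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011).

\bibitem[BMM]{BMM} N. Bergeron, J. Millson and C. Moeglin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017). Numbering as in arXiv:1110.3049.

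\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[Ch]{Ch} K.-T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Big Theta equals small theta generically}, arXiv:2309.06343.

\bibitem[CDP]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016), 473--493.

\bibitem[GM]{GM} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

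\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990), 121--172.

\bibitem[Li]{Li} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem[Me]{Me} S. Merkulov, \emph{Strong homotopy algebras of a K\"ahler manifold}, Int. Math. Res. Not. (1999).

\bibitem[Mi]{Mi} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem[MS]{MS} T. Miyazaki and Y. Saito, \emph{Theta lifts to certain cohomological representations of indefinite orthogonal groups}, arXiv:2307.02926.

\bibitem[MVW]{MVW} C. Moeglin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

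\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem[Pa]{Pa} A. Pajitnov, \emph{Massey products in mapping tori}, arXiv:1610.01136.

\bibitem[SW]{SW} A. Suciu and H. Wang, \emph{Pure virtual braids, resonance, and formality}, Math. Z. 286 (2017).

\bibitem[Su]{Su} H. Sun, \emph{Virtual domination of $3$-manifolds}, Geom. Topol. 19 (2015).

\end{thebibliography}

\end{document}
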